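\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{The Critical Dimension for Wave Equations\\ With Bounded Smooth Nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the system $\Box u=f(u)$ on the Minkowski space $\R^{1+n}$, where $f$ is smooth and has bounded derivatives. The sine-Gordon equation is the basic example. Smooth data are known to give global smooth solutions when $n\le 9$. Tao constructed two-component systems which blow up when $n\ge 11$, leaving open the dimension $n=10$ and the scalar case. We prove that every such system is globally regular when $n=10$, and that scalar equations can blow up in every dimension $n\ge 11$.
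\end{abstract}

\section{Introduction}

Write $(t,x)$ for a point of $\R\times\R^n$ and put $\Box=\partial_t^2-\Delta$. For maps $u$ with values in $\R^\ell$, we look at the Cauchy problem
\begin{equation}\label{eq}
\Box u=f(u),\qquad u(0,\cdot)=\phi,\quad \partial_tu(0,\cdot)=\psi .
\end{equation}
We call $f:\R^\ell\to\R^\ell$ \emph{admissible} if it is smooth, $f(0)=0$, and each of its derivatives of order at least one is bounded. The choice $\ell=1$, $f(u)=-\sin u$ gives the sine-Gordon equation.

Since $f$ is Lipschitz, \eqref{eq} is globally well-posed in $H^1\times L^2$, and $H^2$ regularity is preserved. Higher regularity is a different matter, because the equation for $\partial^2u$ contains the quadratic term $f''(u)\partial u\partial u$. The work of Heinz-von Wahl \cite{HW}, Pecher \cite{Pecher}, Brenner \cite{Brenner} and Brenner-von Wahl \cite{BW} established by 1981 that smooth data give global smooth solutions for $n\le 9$; see \cite{Tao} for an account. In the other direction, Tao \cite{Tao} found for each $n\ge 11$ a bounded admissible $f$, with $\ell=2$, for which a smooth solution blows up. He left the case $n=10$ open. His construction also needs the second component, in order to recover $\Box u$ as a function of $u$, so it does not apply to scalar equations. As far as we know, both questions have stayed open. The obstructions in high dimensions studied by Shao-Wang \cite{SW} and Pineau-Taylor \cite{PT} are of another kind, since they come from the limited smoothness of $f$.

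Here we answer both questions.

\begin{thm}\label{reg}
Suppose that $n\le 10$, $\ell\ge1$ and $f$ is admissible. Then \eqref{eq} has a unique global smooth solution for all $\phi,\psi\in C^\infty(\R^n;\R^\ell)$.
\end{thm}

\begin{thm}\label{blow}
Suppose that $n\ge 11$ and $\ell=1$. Then there are a bounded admissible $f$ and data $\phi,\psi\in C_0^\infty(\R^n)$ such that the smooth solution of \eqref{eq} becomes unbounded in finite time.
\end{thm}

Thus, for any number of components, global regularity holds for all admissible $f$ if and only if $n\le10$. Theorem \ref{reg} assumes neither smallness nor symmetry, and it covers the sine-Gordon equation in $\R^{1+10}$. The nonlinearity in Theorem \ref{blow} is specially constructed, and we do not decide whether the sine-Gordon equation itself is regular for $n\ge11$.

The difficulty can be seen from the heuristic cascade of \cite{Tao}. Suppose that $|\partial u|\sim L^\gamma$ on a space-time ball of radius $1/L$. There $f(u)$ may oscillate at frequency $N=L^\gamma$ and emit a wave whose gradient has size $1/L$. If focusing amplifies this wave by $(N/L)^\kappa$, its gradient reaches $N^{\Phi_\kappa(\gamma)}$, where
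\begin{equation}\label{Phi}
\Phi_\kappa(\gamma)=\kappa-\frac{\kappa+1}{\gamma}.
\end{equation}
For $\kappa>0$, one has $\Phi_\kappa(\gamma)<\gamma$ for all $\gamma>0$ exactly when $\kappa<2+2\sqrt2=4.828\ldots$. Estimates which pass through the energy and the Sobolev inequality give $\kappa=n/2$. This suffices for $n\le9$, but for $n=10$ the iteration stops at $\gamma=3$.

We get past this point and deduce Theorem \ref{reg} from an \textit{a priori} bound for the unknown itself. Let $u_N$ be the part of $u$ at the dyadic frequency $N$.

\begin{thm}\label{apriori}
Let $n=10$, let $f$ be admissible, and let $u$ be a smooth solution of \eqref{eq} on $[0,T)\times\R^{10}$, with $T<\infty$ and compactly supported data. Then for each $\delta>0$ there is a constant $C_\delta$, independent of $N$, such that
\[
\sup_{0\le t<T}\|u_N(t,\cdot)\|_{L^\infty}\le C_\delta N^{-2+\delta}.
\]
\end{thm}

Our main linear estimate resembles one in the work of Lei, Lin and Zhou on the Faddeev model \cite[Theorem 3.1]{LLZ}, which builds on Li-Yu \cite{LiYu}. They bound an undifferentiated wave by duality in the radial-angular norms
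\[
\|F\|_{L^{p,q}}=\big\|\,\|F(r\omega)\|_{L^q_\omega(S^{n-1})}\big\|_{L^p(r^{n-1}dr)} .
\]
Inside a ball they use the Sobolev inequality. Outside it they use a trace inequality on spheres, which costs regularity in the radial direction only. Our estimate has a similar splitting at small scales, with the roles of the two factors exchanged: the wave kernel is integrated in $r$, and the trace inequality is applied to the source. This gains because the frequency $N$ part of $f(u)$ is dominated, up to a harmless error, by functions which vary only on the longer scales $1/L$. For such a majorant $w$ of a function $F$ we obtain
\[
\|e^{it|\nabla|}F_N\|_{L^q}\le C\Big[L^n\Big(\frac{N/L}{1+L|t|}\Big)^{\frac{n-1}2}\Big]^{1-\frac2q}\|w\|_{L^{q'}},
\]
see Theorem \ref{key}. It improves the usual dispersive estimate by at least the factor $(L/N)^{1-2/q}$, and it lowers $\kappa$ to $\frac{n-1}2+\frac1q$. For $n=10$ we are able to take $q=25/8$, which gives $\kappa=4.82$.

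For Theorem \ref{blow} we keep the radial cascade of \cite{Tao} and its exponents. In the scalar case $\Box u$ cannot be prescribed, because $f$ acts wherever $u$ takes a given value. We therefore control the solution only near one backward light cone. At each scale a level set of $u$ is made tangent to this cone to sixth order. This takes eight parameters per scale, and all of them are fixed at once by the Schauder-Tychonoff theorem.

Section 2 collects the linear facts that we need. Section 3 contains the main linear estimate and the proofs of Theorems \ref{apriori} and \ref{reg}. Theorem \ref{blow} is proved in section 4.

\section{Preliminaries on Linear Waves}

We use the standard local theory (see \cite{Sogge}). Data in $C_0^\infty$ give a unique maximal smooth solution of \eqref{eq}. It propagates with speed one and can be continued as long as it stays bounded. On compact intervals of existence it depends continuously, in $C^\infty$, on $f\in C^\infty_{\rm loc}$.

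The letters $L,N$ denote numbers in $\{1,2,4,\dots\}$. Let $\sum_N\Pi_N={\rm Id}$ be a radial Littlewood-Paley decomposition in $x$, with $\Pi_1$ containing the low frequencies. Put $u_N=\Pi_Nu$, $u_{\le N}=\sum_{L\le N}u_L$ and
\[
a_L(x)=L\sup_{y\in\R^n}\frac{|u_L(y)|}{(1+L|x-y|)^n}.
\]
The following properties of Peetre's maximal function can be found in \cite[Sections 1.3, 1.4]{Triebel}.

\begin{lem}\label{peetre}
For $j\ge0$ and $2\le p\le\infty$,
\[
a_L(x)\le(1+L|x-y|)^na_L(y),\quad |\nabla^ju_L|\le C_jL^{j-1}a_L,\quad \|a_L\|_{L^p}\le CL\|u_L\|_{L^p}.
\]
\end{lem}

Next we recall the stationary phase bound for the wave kernel.

\begin{lem}\label{kernel}
Let $\vartheta\in C_0^\infty((0,\infty))$ and $m=\frac{n-1}2$. The convolution kernel $K$ of $e^{it|\nabla|}\vartheta(|\nabla|/N)$ satisfies
\[
|K(x)|\le CN^n(1+N|t|)^{-m}\big(1+N\big||x|-|t|\big|\big)^{-n-1}.
\]
\end{lem}

In the rest of this section $n=11$. We regard radial functions as functions of $(\xi,r)$, where $r=|x|$ and $\xi=t+r$, and we write $\partial=(\partial_\xi,\partial_r)$ in these coordinates. A line $\xi={\rm const}$ is called a \emph{ray}. We also put
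\[
\eta=\xi-2r,\qquad D=\partial_\xi+\tfrac12\partial_r ,
\]
so that $D$ is the $\xi$-derivative at fixed $\eta$. The equation $\Box U=0$ becomes
\begin{equation}\label{free}
2\,\partial_r(r^5DU)=-5r^4\partial_rU .
\end{equation}

Let $P$ be the Legendre polynomial of degree four. Let $F$ be radial, and extended by zero before the initial time. The solution of $\Box u=F$ with zero data is given by the classical formula (see \cite{Rammaha})
\[
\G F=\frac1{2r^5}\int_{\tau\le t}\int_{|r-t+\tau|}^{r+t-\tau}P\Big(\frac{r^2+\rho^2-(t-\tau)^2}{2r\rho}\Big)\rho^5F\,d\rho\,d\tau ,
\]
where $F$ is evaluated at time $\tau$ and radius $\rho$. Substituting $\tau+\rho=\xi-2rs$, we get
\begin{equation}\label{G}
\G F(\xi,r)=r^{-4}\int_0^1\int_{(1-s)r}^\infty P\Big(1-2s+2s(1-s)\frac r\rho\Big)F(\xi-2rs,\rho)\rho^5\,d\rho\,ds .
\end{equation}
Thus $\G F(\xi,r)$ involves only the rays in $[\xi-2r,\xi]$. The argument of $P$ lies in $[-1,1]$. So if $F$ vanishes for $\rho>R$ on these rays, then
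\begin{equation}\label{crude}
|\G F(\xi,r)|\le R^6r^{-4}\|F\|_{L^\infty}.
\end{equation}
If instead $F$ vanishes for $\rho<r$ on these rays, the Taylor expansion of $P$ gives
\begin{equation}\label{expand}
\G F=\sum_{i=0}^4\cS_iI_i,\qquad I_i(\xi)=\int F(\xi,\rho)\rho^{5-i}d\rho ,
\end{equation}
where
\begin{equation}\label{S1}
\cS_iJ(\xi,r)=\frac{2^i}{i!}\,r^{i-4}\int_0^1s^i(1-s)^iP^{(i)}(1-2s)J(\xi-2rs)\,ds .
\end{equation}
By Rodrigues' formula, the polynomial in \eqref{S1} is a multiple of the derivative of order $4-i$ of $s^4(1-s)^4$. Integration by parts yields
\begin{equation}\label{S2}
\cS_iJ(\xi,r)=c_i\int_0^1s^4(1-s)^4J^{(4-i)}(\xi-2rs)\,ds,\qquad c_0=\tfrac23 .
\end{equation}
In particular $\cS_0J$ is a multiple of the mean of $J^{(4)}(t+x\cdot\omega)$ over $\omega\in S^{10}$. It is therefore a smooth free wave when $J$ is smooth.

\begin{lem}\label{Slem}
With the norms of $J$ taken over $[\xi-2r,\xi]$, one has
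\begin{align}
|\cS_iJ(\xi,r)|&\le C(1+r)^{i-4}\|J\|_{C^4},\label{Sa}\\
|\cS_iJ(\xi,r)|&\le C(1+r)^{i-5}\big(\|J\|_{C^4}+\|J\|_{L^1}\big),\label{Sb}\\
r^j|\partial^j\cS_iJ(\xi,r)|&\le C\|J\|_{C^6}\qquad(0<r\le2,\ 0\le j\le7).\label{Sc}
\end{align}
\end{lem}
\begin{proof}
The first two bounds follow from \eqref{S2} for $r\le1$ and from \eqref{S1} for $r\ge1$. For the third, write \eqref{S2} as
\[
c_i(2r)^{-9}\int_\eta^\xi(\xi-z)^4(z-\eta)^4J^{(4-i)}(z)\,dz .
\]
When the integral is differentiated in $(\xi,\eta)$, a boundary term first appears at the fifth derivative. Hence its derivatives of order $j\le7$ are bounded by $Cr^{9-j}\|J^{(4-i)}\|_{C^2}$ for $r\le2$.
\end{proof}

\section{Proof of Theorem \ref{reg}}

We start with the linear estimate. Its proof uses norms built from cubes, which have appeared before in low regularity problems; see for example \cite{Tao99}.

\begin{thm}\label{key}
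Let $n\ge2$, $m=\frac{n-1}2$, $L\le N$ and $2\le q\le\infty$, and let $\vartheta$ be as in Lemma \ref{kernel}. Assume that $|F|\le w$, and that $w(x)\le C_0w(y)$ whenever $|x-y|\le\sqrt n/L$. Then
\begin{equation}\label{keyest}
\big\|e^{it|\nabla|}\vartheta(|\nabla|/N)F\big\|_{L^q}\le C\Big[L^n\Big(\frac{N/L}{1+L|t|}\Big)^m\Big]^{1-\frac2q}\|w\|_{L^{q'}},
\end{equation}
where $C$ depends only on $n$, $\vartheta$ and $C_0$.
\end{thm}
\begin{proof}
Tile $\R^n$ by cubes $Q$ of side $1/L$. Write $F=\sum w_QF_Q$ with $w_Q=\sup_Qw$ and $|F_Q|\le1_Q$. Keeping the $F_Q$ fixed, consider the linear map
\[
\mathcal T:\ c=(c_Q)\longmapsto K*H,\qquad H=\sum_Qc_QF_Q .
\]
Plancherel's theorem gives $\|\mathcal Tc\|_{L^2}\le CL^{-n/2}\|c\|_{\ell^2}$.

A sphere of radius $r$ meets each cube in a set of area at most $C\min(r,1/L)^{n-1}$. So for every center $x$ we have the trace inequality
\begin{equation}\label{trace}
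r^{n-1}\|H(x-r\omega)\|_{L^1_\omega}\le C\min(r,1/L)^{2m}\|c\|_{\ell^1}.
\end{equation}
Pairing it with Lemma \ref{kernel} in polar coordinates about $x$, we find
\begin{align*}
|\mathcal Tc(x)|&\le\int_0^\infty\|K(r\omega)\|_{L^\infty_\omega}\|H(x-r\omega)\|_{L^1_\omega}r^{n-1}dr\\
&\le CN^{2m}(1+N|t|)^{-m}\min\big(|t|+1/N,\,1/L\big)^{2m}\|c\|_{\ell^1}.
\end{align*}
The factor in front of $\|c\|_{\ell^1}$ is at most $C(1+N|t|)^m\le C(N/L)^m$ when $L|t|\le1$. It is at most $C(N/L)^m(L|t|)^{-m}$ when $L|t|\ge1$. By the Riesz-Thorin theorem,
\[
\|\mathcal Tc\|_{L^q}\le CL^{-n/q}\Big(\frac{N/L}{1+L|t|}\Big)^{m(1-\frac2q)}\|c\|_{\ell^{q'}} .
\]
Take $c_Q=w_Q$. Then $\|c\|_{\ell^{q'}}\le C_0L^{n/q'}\|w\|_{L^{q'}}$, and \eqref{keyest} follows.
\end{proof}

From now on in this section $n=10$, and $u$ is as in Theorem \ref{apriori}. We write $X\lessapprox Y$ if $X\le C_\delta N^\delta Y$ for every $\delta>0$, uniformly in $N$, in $L\le N$ and in $t\in[0,T)$. The constants may depend on $T$, $f$ and the data. For $2\le q\le\infty$, let $E(\gamma,q)$ be the statement
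\[
N\|u_N(t,\cdot)\|_{L^q}\lessapprox N^{\gamma-10/q}.
\]
It stays true when $\gamma$ is increased and, by Bernstein's inequality, when $q$ is increased.

Since $\|f(u)\|_{H^1}\le C\|u\|_{H^1}$, the energy inequality and Gronwall's lemma bound $u$ in $H^2$ on $[0,T)$. Hence $E(4,2)$ holds. This also disposes of $N=1$ in all that follows. The free wave with data $(\phi,\psi)$ satisfies every $E(\gamma,q)$, so only the Duhamel term has to be estimated.

\begin{lem}\label{split}
Assume $E(\gamma_0,2)$ with $0\le\gamma_0\le4$. For $N\ge2$ one can write $\Pi_Nf(u)=G+\sum_{L\le N}F_L$, where
\[
\|G\|_{L^2}\lessapprox N^{\gamma_0-6},\qquad |F_L|\lessapprox(a_L/N)^\beta\quad\hbox{for all }1\le\beta\le7 .
\]
\end{lem}
\begin{proof}
Put $v=u_{\le N}$. As $f$ is Lipschitz,
\[
\|\Pi_N(f(u)-f(v))\|_{L^2}\le C\|u-v\|_{L^2}\lessapprox N^{\gamma_0-6},
\]
and we include this term in $G$. The chain rule, Young's inequality and Lemma \ref{peetre} give $N^{-1}|\nabla f(v)|\le C\sum_{L\le N}a_L/N$ and
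\begin{align*}
N^{-7}|\nabla^7f(v)|&\le CN^{-7}\sum_{j=1}^7|\nabla^jv|^{7/j}\lessapprox\sum_{L\le N}\Big(\frac LN\Big)^7\sum_{j=1}^7\Big(\frac{a_L}L\Big)^{7/j}\\
&\le C\sum_{L\le N}\Big[\Big(\frac{a_L}N\Big)^7+\Big(\frac LN\Big)^7\frac{a_L}L\Big].
\end{align*}
For $k=1$ and $k=7$, the operator $\Pi_N$ is $N^{-k}\nabla^k$ followed by convolution with $N^{10}\zeta_k(Nx)$, for a tensor-valued Schwartz function $\zeta_k$. Since $L\le N$, the first inequality of Lemma \ref{peetre} shows that this convolution preserves both pointwise bounds, up to a constant.

Use the first bound at the points where some $a_L\ge N$, and the second bound elsewhere. This gives
\[
|\Pi_Nf(v)|\lessapprox\sum_{L\le N}\min\Big\{\frac{a_L}N,\Big(\frac{a_L}N\Big)^7\Big\}+\sum_{L\le N}\Big(\frac LN\Big)^7\frac{a_L}L .
\]
Now divide $\Pi_Nf(v)$ pointwise in proportion to the terms on the right. The terms of the first sum give the $F_L$. The second sum has $L^2$ norm $\lessapprox\sum(L/N)^7L^{\gamma_0-6}\le CN^{\gamma_0-6}$, so its share can be added to $G$.
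\end{proof}

\begin{prop}\label{step}
Let $1\le\gamma\le4$, $q_0\ge2$, $\frac{18}7<q<\infty$ and $\kappa=\frac92+\frac1q$. Suppose that
\begin{equation}\label{cond}
\gamma q_0\le(\kappa+1)q' .
\end{equation}
Then $E(\gamma,q_0)$ implies $E(\Phi_\kappa(\gamma),q)$, with $\Phi_\kappa$ as in \eqref{Phi}.
\end{prop}
\begin{proof}
By $E(\gamma,q_0)$ and Lemma \ref{peetre},
\begin{equation}\label{maj}
\|(a_L/N)^\beta\|_{L^p}\lessapprox N^{-\beta}L^{\gamma\beta-10/p}\qquad\hbox{if }p\beta\ge q_0 .
\end{equation}

We first improve the $L^2$ bound. Take $p=2$ and $\beta=5/\gamma\in[1,7]$. This is allowed in \eqref{maj}, because $\gamma q_0\le(\kappa+1)q'<\frac{106}{11}<10$. Under $E(\gamma_0,2)$, Lemma \ref{split} then gives
\[
\|\Pi_Nf(u)\|_{L^2}\lessapprox N^{\gamma_0-6}+N^{-5/\gamma}.
\]
The energy inequality turns this into $E(\max\{\gamma_0-1,5-5/\gamma\},2)$. Starting from $\gamma_0=4$, we reach $E(5-5/\gamma,2)$ in at most four steps.

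Now apply Lemma \ref{split} with $\gamma_0=5-5/\gamma$. The Duhamel term in $Nu_N$ is
\[
\int_0^t\sin\big((t-\tau)|\nabla|\big)\vartheta(|\nabla|/N)\Big(G+\sum_{L\le N}F_L\Big)(\tau)\,d\tau ,
\]
where $\vartheta\in C_0^\infty((0,\infty))$ is chosen so that $\vartheta(|\nabla|/N)\Pi_N=N|\nabla|^{-1}\Pi_N$. By Bernstein's inequality, the contribution of $G$ to its $L^q$ norm is $\lessapprox N^{4-5/\gamma-10/q}$. This is acceptable, since
\[
\Phi_\kappa(\gamma)-(4-5/\gamma)=(\kappa-4)(1-1/\gamma)\ge0 .
\]

For $F_L$ we use Theorem \ref{key}, with $w$ a multiple of $(a_L/N)^\beta$ and $\beta=(\kappa+1)/\gamma\in[1,7]$. Put $\nu=\frac92(1-\frac2q)=\kappa-\frac{10}q$. Since $q>18/7$ we have $\nu>1$, and so $\int_0^\infty(1+L\tau)^{-\nu}d\tau\le C/L$. By \eqref{cond}, the bound \eqref{maj} holds with $p=q'$. Hence the contribution of $F_L$ is
\[
\lessapprox L^{-1}L^{10-20/q}\Big(\frac NL\Big)^{\nu}N^{-\beta}L^{\gamma\beta-10/q'}
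=N^{\nu-\beta}L^{\gamma\beta-\kappa-1}=N^{\Phi_\kappa(\gamma)-10/q}.
\]
The sum over $L\le N$ costs only a factor $\log N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
We iterate Proposition \ref{step} with two values of $q$. Note that
\[
\gamma-\Phi_\kappa(\gamma)=(\gamma^2-\kappa\gamma+\kappa+1)/\gamma .
\]

First let $q=\frac83$, so that $\kappa=\frac{39}8$ and $(\kappa+1)q'=\frac{47}5$. Since $4\cdot2<\frac{47}5$, the statement $E(4,2)$ gives $E(\frac{109}{32},\frac83)$. Since $\frac{109}{32}\cdot\frac83<\frac{47}5$, we may continue with $q_0=q$ for all $\gamma\in[1,\frac{109}{32}]$. The roots of $\gamma^2-\kappa\gamma+\kappa+1$ are $(39\pm\sqrt{17})/16$, and both are less than $\frac{27}{10}$. Thus $\gamma-\Phi_\kappa(\gamma)$ has a positive lower bound on $[\frac{27}{10},\frac{109}{32}]$. Finitely many steps give $E(\frac{27}{10},\frac83)$, and therefore $E(\frac{27}{10},\frac{25}8)$.

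Next let $q_0=q=\frac{25}8$, so that $\kappa=\frac{241}{50}$. Condition \eqref{cond} holds for $\gamma\le\frac{27}{10}$, because
\[
\frac{27}{10}\cdot\frac{25}8=\frac{135}{16}<\frac{291}{34}=(\kappa+1)q' .
\]
This time $\kappa^2-4(\kappa+1)=-\frac{119}{2500}<0$. So $\gamma-\Phi_\kappa(\gamma)$ has a positive lower bound on $[1,\frac{27}{10}]$, and finitely many steps give $E(1,q)$. As $\Phi_\kappa(1)=-1$, one more step gives $E(-1,q)$. Hence $E(-1,\infty)$ holds, which is the assertion.
\end{proof}

Summing over $N$ shows that $u$ is bounded on $[0,T)\times\R^{10}$, so $u$ continues past $T$. With time reversal, this proves Theorem \ref{reg} for $n=10$ and compactly supported data. Finite speed of propagation removes the assumption on the support. For $n<10$, regard the data as functions on $\R^{10}$. By uniqueness the solution does not depend on the added variables. Theorem \ref{reg} is proved.

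\section{Blowup for Scalar Equations}

It suffices to prove Theorem \ref{blow} for $n=11$. For larger $n$, multiply the data by a cutoff in the remaining variables which equals one on a large ball, and use finite speed of propagation. We work in the coordinates of section 2 and move the initial time to $t=-T$.

\bigskip\noindent\textbf{The profile}\medskip

Fix a smooth function $g:[0,\infty)\to(0,2]$ with the following properties:
\begin{itemize}
\item $g=2$ on $[0,\frac14]$, $g=1-(r-1)^6$ near $r=1$, and $g=r^{-5}$ for $r\ge2$;
\item $g(r)=1$ exactly when $r\in\{\frac12,1\}$, and $g'(\frac12)<0$;
\item $b:=10\int_0^1r^3(g-1)\,dr>0$.
\end{itemize}
The last property holds if $g$ is close enough to $1$ on $[\frac12,1]$.

By \eqref{S2},
\[
r^9\cS_0J(0,r)=\frac23\int_0^r\rho^4(r-\rho)^4J^{(4)}(-2\rho)\,d\rho .
\]
Hence $\cS_0J(0,r)=g(r)$ if we take $J^{(4)}(-2r)=(r^9g)^{(5)}/(16r^4)$. The right side is smooth up to $r=0$ and vanishes for $r\ge2$. We may therefore choose $J\in C_0^\infty(\R)$ with $J=0$ on $(-\infty,-4]$. Put $U=\cS_0J$. By \eqref{free},
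\begin{equation}\label{DU}
DU(0,1)=-\frac52\int_0^1r^4g'\,dr=b .
\end{equation}

For a function $V(\xi,r)$ set
\[
\Lambda V=(V,\partial_rV,\dots,\partial_r^6V,DV)(0,1)\in\R^8 .
\]
The passage from $g$ to $J$ on $(-\infty,0]$ is linear, and it applies equally to perturbations of $g$ in $C_0^\infty((0,2))$. On such perturbations, the seven derivatives at $r=1$ and the integral in \eqref{DU} are linearly independent functionals. We thus obtain $J_\lambda\in C_0^\infty(\R)$, affine in $\lambda\in\R^8$ and vanishing on $(-\infty,-4]$, such that
\[
J_0=J,\qquad \Lambda U_\lambda=\Lambda U+\lambda,\qquad\hbox{where }U_\lambda=\cS_0J_\lambda .
\]
Finally, there are $\varphi_\lambda\in C_0^\infty(\R)$, affine in $\lambda$ and supported in a fixed interval $[-M,M]$, with
\begin{equation}\label{abel}
\int_\R\varphi_\lambda(by-z^6)\,dz=J_\lambda(y)\qquad(y\le0).
\end{equation}
Indeed \eqref{abel} is Abel's equation. It is solved by $\varphi_\lambda(x)=\frac3{2\pi b}\int_0^\infty J_\lambda'(\frac{x-\tau}b)\tau^{-1/6}d\tau$, which we cut off in $x>0$.

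\bigskip\noindent\textbf{The nonlinearity and its parameters}\medskip

Let $\ep_0>0$ be small. For $k\ge0$ define
\[
\ep_{k+1}=\ep_k^{5/2},\qquad r_k=\ep_k^4,\qquad A_k=\ep_k^{-6},\qquad \rho_k=\ep_k^{16/5},
\]
and put $T=\rho_0$. Let $\Sigma$ be the set of sequences $\sigma=(\sigma_k)_{k\ge1}$ in the closed unit ball of $\R^8$. It is convex, and compact in the product topology. For $\sigma\in\Sigma$ the function
\[
f_\sigma(u)=\sum_{k\ge0}\varphi_{\sigma_{k+1}}(u-A_k)
\]
is bounded and admissible, since the summands have disjoint supports not containing $0$. At $t=-T$ we fix radial $C_0^\infty$ data which agree on $|x|\le T$ with those of the free wave $A_0U(\xi/r_0,r/r_0)$.

\emph{Assume that for every $\sigma\in\Sigma$ the solution $u$ of $\Box u=f_\sigma(u)$ with these data is smooth for all $t\ge-T$.} We shall reach a contradiction. By the continuation criterion, this proves Theorem \ref{blow}.

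Each $u$ is radial, by uniqueness. Write $F=f_\sigma(u)$. Take a smooth $0\le\chi\le1$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. In the cone $\{t\ge-T,\ \xi\le0\}$ define
\[
W_k=u-\G\big(\chi(r/\rho_k)F\big),\qquad V_k(\xi,r)=A_k^{-1}W_k(r_k\xi,r_kr).
\]
These functions are smooth. Since $r\le\rho_0$ in the cone, $V_0=U$. By continuous dependence on $f$, each $\Lambda V_k$ is a continuous function of $\sigma$. Let $\pi$ be the radial retraction of $\R^8$ onto its unit ball. The Schauder-Tychonoff theorem gives $\sigma\in\Sigma$ with
\begin{equation}\label{fix}
\sigma_k=\pi(\sigma_k+\Lambda U-\Lambda V_k)\qquad\hbox{for all }k\ge1 .
\end{equation}
We fix such a $\sigma$.

\begin{prop}\label{ind}
Let $\theta>0$ be small, and then let $\ep_0$ be small. For every $k\ge0$ we have $\Lambda V_k=\Lambda U$. Moreover, at the points of the rescaled cone with $-\ep_k\le\xi\le0$,
\begin{align}
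r^j|\partial^j(V_k-U)|&\le\theta&&(0<r\le2,\ 0\le j\le7),\label{H1}\\
|V_k-g(r)|&\le\theta&&(0<r\le2\ep_k^{-4/5}),\label{H2}\\
A_kV_k&\ge\tfrac32A_{k-1}&&(0<r\le2\ep_k^{-4/5},\ k\ge1).\label{H3}
\end{align}
\end{prop}

This gives the contradiction. Indeed $V_k(0,1)=1$, so \eqref{crude} shows that at $(\xi,r)=(0,r_k)$
\[
u=A_k+O(\rho_k^6r_k^{-4})=A_k+O(1).
\]
Thus $u$ is unbounded near the vertex of the cone.

\begin{proof}[Proof of Proposition \ref{ind}]
Choose $\mu\in(0,\frac1{10})$ so that $g'<0$ for $|r-\frac12|\le\mu$, and so that $g=1-(r-1)^6$ and $DU(0,r)\ge\frac34b$ for $|r-1|\le2\mu$. Choose $\theta\le\frac1{10}$ so small that $|g-1|>2\theta$ whenever $|r-\frac12|\ge\mu$ and $|r-1|\ge\mu$. Decrease $\theta$ so that, for small $\ep_0$ and some fixed $c>0$, \eqref{H1} implies
\begin{equation}\label{signs}
\begin{gathered}
\partial_rV_k\le-c\qquad(|r-\tfrac12|\le\mu),\\
DV_k\ge b/2,\quad\partial_r^6V_k(0,r)\le-6!/2\qquad(|r-1|\le2\mu).
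\end{gathered}
\end{equation}
All constants below are independent of $k$, $\sigma$ and $\ep_0$.

The case $k=0$ holds because $V_0=U$ and $\partial_\xi U$ is bounded. Suppose that the assertions hold for $k$. Write
\[
\ep=\ep_k,\qquad A=A_k=\ep^{-6},\qquad V=V_k,\qquad\lambda=\sigma_{k+1},
\]
and measure $\xi$ and $r$ in units of $r_k$. In these units $\rho_k$, $\rho_{k+1}$ and $r_{k+1}$ become $\ep^{-4/5}$, $\ep^4$ and $\ep^6$. Also $A_{k+1}=\ep^{-15}$. By scaling and \eqref{crude},
\begin{equation}\label{dec}
u=AV+e,\qquad e=\ep^8\G\big(\chi(\ep^{4/5}r)F\big),\qquad|e|\le C\ep^{16/5}r^{-4}\le\ep^3r^{-4}.
\end{equation}
Steps 1 to 3 take place on the rays $-\ep\le\xi\le0$.

\medskip\noindent\textit{Step 1. Location of the source.}
If $\ep^2\le r\le\frac14$, then \eqref{H2} and \eqref{dec} give $|u-2A|\le\theta A+\ep^{-5}$, so that $F=0$.

Let $\frac14\le r\le2\ep^{-4/5}$. Then $|e|\le1$. By \eqref{H2} we have $u<A_{k+1}-M$, and by \eqref{H3} we have $u>A_{k-1}+M$ if $k\ge1$. Consequently
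\begin{equation}\label{Fform}
F=\varphi_\lambda\big(A(V-1)+e\big).
\end{equation}
This vanishes unless $|V-1|\le(M+1)\ep^6$, which forces $|g-1|\le2\theta$. Therefore
\[
\chi(\ep^{4/5}r)F=F_0+F_1+F_2 ,
\]
where $F_0,F_1,F_2$ are the restrictions of $F$ to $r\le\ep^2$, $|r-\frac12|\le\mu$ and $|r-1|\le\mu$. The functions $F_1$ and $F_2$ are smooth.

\medskip\noindent\textit{Step 2. Derivatives of the error.}
We claim that
\begin{equation}\label{De}
|(\ep^6D)^je|\le C\ep^3,\qquad|(\ep^6D)^jF|\le C\qquad(\tfrac14\le r\le2,\ 0\le j\le6).
\end{equation}
By \eqref{Fform} and \eqref{H1}, the first bound up to order $j$ implies the second up to order $j$. The case $j=0$ is contained in \eqref{dec}. In null coordinates, with $r=\frac{\xi-\eta}2$ and $\rho=\frac{\xi'-\eta'}2$,
\[
e=\frac{\ep^8}4\int_\eta^\xi\int_{-\infty}^\eta Z\,\chi(\ep^{4/5}\rho)F\,d\eta'\,d\xi',\qquad
Z=\frac{\rho^5}{r^5}P\Big(1-\frac{(\xi-\xi')(\eta-\eta')}{2r\rho}\Big).
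\]
Apply $D^j$, which is $\partial_\xi^j$ at fixed $\eta$. Since $0\le\eta-\eta'\le2\rho$, we have $|D^jZ|\le C\rho^5$. So the term in which all derivatives fall on $Z$ is $O(\ep^{16/5})$.

The other terms are integrals over the ray $\xi'=\xi$. There $\rho\ge r\ge\frac14$, so the source is $F_1+F_2$. These terms have bounded coefficients and contain only $D^i(F_1+F_2)$ with $i\le j-1$. By induction on $j$ they are $O(\ep^{8-6(j-1)})$. This proves \eqref{De}.

\medskip\noindent\textit{Step 3. Integrals along rays.}
For $l=1,2$, $0\le i\le4$ and $-\ep^{-5}\le y\le0$ put
\[
I_{l,i}(y)=\ep^{-1}\int F_l(\ep^6y,\rho)\rho^{5-i}d\rho .
\]
If $\eta$ is used as the variable of integration, then $d/dy$ acts on the integrand as $\ep^6D$. By \eqref{signs}, the support of $F_1$ meets each ray in a set of length $O(\ep^6)$. Hence \eqref{De} gives
\begin{equation}\label{I1}
\|I_{1,i}\|_{C^6}\le C\ep^5 .
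\end{equation}

Near $r=1$ write $\xi=\ep^6y$ and $r=1+\ep z+\xi/2$, so that $z$ depends only on $\eta$. From $\Lambda V=\Lambda U$, \eqref{signs} and Taylor's formula we get
\[
A(V-1)\le\tfrac12(by-z^6).
\]
Since $y\le0$, the support of $F_2$ lies in a fixed box $|y|,|z|\le C$. We take the box large enough to contain also the support of $\varphi_\lambda(by-z^6)$ in $y\le0$. On this box, $\Lambda V=\Lambda U$, \eqref{H1} and \eqref{De} give
\[
A(V-1)+e=by-z^6+O(\ep),
\]
and the first six $y$-derivatives of the error are also $O(\ep)$. Since $d\rho=\ep\,dz$ along a ray, \eqref{abel} yields
\begin{equation}\label{I2}
\|I_{2,i}-J_\lambda\|_{C^6}\le C\ep,\qquad{\rm supp}\,I_{2,i}\subset[-C,0].
\end{equation}

\medskip\noindent\textit{Step 4. The emitted wave.}
Consider $v=\ep^8\G(F_1+F_2)$ in the region $-\ep^2\le\xi\le0$, $r\le\ep^2$. Only the rays in $[-3\ep^2,0]$ are involved. Put $\xi=\ep^6y$ and $r=\ep^6R$. By \eqref{expand} and \eqref{S1},
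\[
\ep^{15}v=\sum_{i=0}^4\ep^{6i}\,\cS_i(I_{1,i}+I_{2,i})(y,R).
\]
Here $R\le\ep^{-4}$, so that $\ep^5(1+R)\le2\ep$. Apply \eqref{Sa} to $I_{1,i}$, and apply \eqref{Sb} to $I_{2,0}-J_\lambda$ and to $I_{2,i}$ for $i\ge1$. With \eqref{I1} and \eqref{I2} this gives
\begin{equation}\label{v1}
|\ep^{15}v-U_\lambda(y,R)|\le C\ep(1+R)^{-5}.
\end{equation}
In the same way \eqref{Sc} gives
\begin{equation}\label{v2}
R^j\big|\partial_{y,R}^j\big(\ep^{15}v-U_\lambda\big)\big|\le C\ep\qquad(0<R\le2,\ 0\le j\le7).
\end{equation}
By \eqref{Sb} we also have $|U_\lambda|+|\partial_yU_\lambda|\le C(1+R)^{-5}$.

\medskip\noindent\textit{Step 5. Absence of sources between the two scales.}
Let $-\ep^2\le\xi\le0$ and $\ep^4\le r\le\ep^2$. Then $u=AV+v+\ep^8\G F_0$. Since $R\ge\ep^{-2}$, Step 4 gives $|v|\le C\ep^{-5}$. By \eqref{crude}, $|\ep^8\G F_0|\le C\ep^{20}r^{-4}\le C\ep^4$. Thus $|u-2A|\le A/2$, and $F=0$ at these points.

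It follows that $F_0=\chi(r/\ep^4)F$ on the rays in $[-\ep^2,0]$. So $W_{k+1}=AV+v$ wherever $\xi-2r\ge-\ep^2$. In particular
\begin{equation}\label{next}
V_{k+1}(y,R)=\ep^9V(\ep^6y,\ep^6R)+\ep^{15}v
\end{equation}
for $-\ep_{k+1}\le y\le0$ and $0<R\le2\ep^{-2}=2\ep_{k+1}^{-4/5}$.

\medskip\noindent\textit{Step 6. Conclusion.}
By \eqref{H1} and \eqref{H2}, the first term in \eqref{next} lies between $\frac32\ep^9$ and $3\ep^9$, and its derivatives of order $j\le7$ are $O(\ep^9R^{-j})$. With \eqref{v2} we obtain
\[
\Lambda V_{k+1}=\Lambda U+\lambda+O(\ep).
\]
The argument of $\pi$ in \eqref{fix}, at the index $k+1$, is therefore $O(\ep)$, and $\pi$ leaves it unchanged. Hence $\Lambda V_{k+1}=\Lambda U$ and $|\lambda|\le C\ep$.

Now \eqref{H1} for $k+1$ follows from \eqref{v2} and \eqref{next}. Since $|\lambda|+|y|\le C\ep$, the bounds \eqref{v1} and \eqref{Sb} give
\[
\ep^{15}v=g(R)+O\big(\ep(1+R)^{-5}\big).
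\]
This proves \eqref{H2} for $k+1$. It also shows that $v>0$, because $g(R)$ is comparable to $(1+R)^{-5}$. Then \eqref{next} gives $V_{k+1}\ge\frac32\ep^9=\frac32A_k/A_{k+1}$, which is \eqref{H3}. The induction is complete, and so is the proof of Theorem \ref{blow}.
\end{proof}

\end{document}
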